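\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The three-phase Friedland--Hayman inequality]{The sharp three-phase Friedland--Hayman inequality in every dimension, and multiple points of competition-diffusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the characteristic constants of three disjoint subsets of a sphere of any dimension add up to at least $9/2$, with equality only for three equal lunes. This settles the Bishop--Friedland--Hayman problem in all dimensions. The result follows from a dimension-free inequality in Gauss space, which we prove by localization on circles. It yields the sharp three-phase Alt--Caffarelli--Friedman formulae, both elliptic and parabolic. As an application, the segregated profiles of Lotka--Volterra systems, in any dimension and with arbitrary asymmetric competition rates, vanish to order at least $3/2$ at their multiple points. This order occurs if and only if three of the species satisfy the condition that excludes spirals in the plane.
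\end{abstract}

\maketitle

\section{Introduction}

This paper determines, in every dimension, how slowly three segregated subharmonic densities can vanish at a common point. For two densities the answer is given by the Friedland--Hayman inequality, on which the Alt--Caffarelli--Friedman monotonicity formula rests. We prove its sharp counterpart for three densities. We then apply it to strongly competing systems with asymmetric rates, for which the Almgren formula is not available.

Let $\Omega\subset\R^N$ be open, $N\ge2$, and let $a_{ij}>0$ for $i\neq j$. As $\beta\to+\infty$, locally uniformly bounded non-negative solutions of
\[
-\Delta u_i=-\beta u_i\sum_{j\neq i}a_{ij}u_j,\qquad i=1,\dots,k,
\]
converge along subsequences to elements of a class $\Scal(\Omega)$, see \cite{CTV1}. This class consists of the continuous $U=(u_1,\dots,u_k)\in H^1_\loc(\Omega;\R^k)$ such that
\[
u_i\ge0,\qquad u_iu_j=0\ \ (i\ne j),\qquad -\Delta u_i\le0,\qquad -\Delta\widehat u_i\ge0,
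\]
where $\widehat u_i=u_i-\sum_{j\ne i}\frac{a_{ij}}{a_{ji}}u_j$. The \emph{multiplicity} $m(x)$ is the number of components that do not vanish identically in any neighborhood of $x$.

In the plane, Terracini, Verzini and Zilio \cite{TVZ} showed, for non-degenerate Dirichlet data, that the interfaces are asymptotic to logarithmic spirals at the points with $m\ge3$. Where exactly the species $i,j,l$ meet, the vanishing order is
\begin{equation}\label{eq:planar}
\frac32+\frac23\,\alpha_{ijl}^2,\qquad \alpha_{ijl}=\frac1{2\pi}\log\frac{a_{ij}a_{jl}a_{li}}{a_{ji}a_{lj}a_{il}}.
\end{equation}
Their proof uses conformal maps and planar topology, and they ask what remains true for $N\geq 3$.

Product formulae of Alt--Caffarelli--Friedman type only require subharmonicity, so asymmetry does not affect them. Their exponent, however, is the value of an optimal partition problem \cite{CTV2}. Let us call \emph{triple} three non-negative, non-trivial functions whose pairwise products vanish almost everywhere. The \emph{characteristic constant} $\chi(f)\geq 0$ of a non-trivial $f\in H^1(\Sph^{N-1})$ is defined by
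\[
\chi(\chi+N-2)=\int|\nabla f|^2\Big/\int f^2 .
\]
For an open set $\omega\subset\Sph^{N-1}$, $\chi(\omega)$ is the constant of a first Dirichlet eigenfunction. The model triple is
\[
Y_i(x)=\begin{cases}r^{3/2}\left|\sin\frac32\vartheta\right| &\text{if }\frac{2\pi}3(i-1)<\vartheta<\frac{2\pi}3i,\\ 0&\text{otherwise,}\end{cases}\qquad i=1,2,3,
\]
where $(r,\vartheta)$ are polar coordinates for $(x_1,x_2)$. A \emph{$Y$-triple} is a triple $(c_iY_i\circ O)_i$ with $c_i>0$ and $O$ orthogonal.

Friedland and Hayman \cite{FH} obtained lower bounds on the sum of the characteristic constants of any number of disjoint sets, which are sharp for two sets. Bishop \cite[Conjecture 6]{Bi} conjectured that three equal lunes minimize the sum of the first eigenvalues on $\Sph^2$. The problem is stated in all dimensions in \cite{OV1}. The sharp results in the literature concern the easier problem of minimizing the \emph{largest} of the three eigenvalues. This was solved on $\Sph^2$ by Helffer, Hoffmann-Ostenhof and Terracini \cite{HHT}, on all spheres by Ognibene and Velichkov \cite{OV1}, building on \cite{ST}, and for the disk and the harmonic oscillator by Sundqvist \cite{Su}. A bound on the maximum does not give the sharp product formula, which needs the sum; the three-phase formulae in \cite{CTV2,Ve} have a non-explicit exponent. Our main result is the following.

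\begin{theorem}\label{thm:sphere}
Let $N\ge2$. Every triple in $H^1(\Sph^{N-1})$ satisfies
\[
\chi(f_1)+\chi(f_2)+\chi(f_3)\ge\frac92,
\]
with equality if and only if it is the trace of a $Y$-triple. In particular, for pairwise disjoint, non-empty open sets $\omega_i\subset\Sph^{N-1}$,
\[
\sum_{i=1}^3\chi(\omega_i)\ge\frac92,\qquad \sum_{i=1}^3\lambda_1(\omega_i)\ge\frac94(2N-1).
\]
\end{theorem}

Adding a variable does not change the degree of a homogeneous function, so the statement becomes stronger as $N$ grows. We deduce it from an inequality for the standard Gaussian measure $\gamma$. The two-phase version of this inequality is due to Beckner, Kenig and Pipher, see \cite[Chapter 12]{CS}.

\begin{theorem}\label{thm:gauss}
Let $N\ge2$. Every triple in $H^1(\R^N,\gamma)$ satisfies
\[
\sum_{i=1}^3\frac{\int|\nabla u_i|^2\,d\gamma}{\int u_i^2\,d\gamma}\ge\frac92,
\]
with equality if and only if it is a $Y$-triple.
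\end{theorem}

These inequalities give the sharp three-phase forms of the formulae of Alt, Caffarelli and Friedman \cite{ACF} and of Caffarelli \cite{Ca}.

\begin{theorem}\label{thm:mono}
\begin{enumerate}
\item Let $(u_1,u_2,u_3)$ be a triple of continuous subharmonic functions in $B_R\subset\R^N$. Then
\[
J(r)=\frac1{r^9}\prod_{i=1}^3 I_i(r),\qquad I_i(r)=\int_{B_r}\frac{|\nabla u_i|^2}{|x|^{N-2}}\,dx,
\]
is non-decreasing in $(0,R)$. It is a positive constant if and only if the triple is a $Y$-triple.
\item Let $(u_1,u_2,u_3)$ be a triple of continuous subcaloric functions of polynomial growth in $\R^N\times[-1,0]$, and let $G$ be the heat kernel. Then
\[
\frac1{t^{9/2}}\prod_{i=1}^3\int_0^t\!\!\int_{\R^N}|\nabla u_i(x,-s)|^2G(x,s)\,dx\,ds
\]
is non-decreasing in $(0,1)$. It is constant for $Y$-triples.
\end{enumerate}
\end{theorem}

Returning to competing species, we obtain in every dimension the lower bound contained in \eqref{eq:planar}, and we characterize when it is attained.

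\begin{theorem}\label{thm:LV}
Let $U\in\Scal(B_1)$ be bounded, with $m(0)\ge3$. Then
\begin{equation}\label{eq:growth}
\sup_{B_r}|U|\le Cr^{3/2}\sup_{B_1}|U|\qquad\text{for }0<r<1.
\end{equation}
If $\alpha_{ijl}=0$ for some distinct $i,j,l$, then the exponent $3/2$ is attained by an element of $\Scal(B_1)$. Otherwise \eqref{eq:growth} holds with exponent $3/2+\delta$. The constants $C$ and $\delta>0$ depend only on $N$ and on the matrix $(a_{ij})$.
\end{theorem}

\begin{remark}
Theorem \ref{thm:mono} also gives the Denjoy--Carleman--Ahlfors theorem for three tracts in $\R^N$. If $v$ is continuous and subharmonic in $\R^N$ and $\{v>0\}$ has at least three components, then $\liminf_{r\to\infty}r^{-3/2}\sup_{B_r}v>0$. Indeed, the restrictions of $v$ to three components form a subharmonic triple, and $I_i(r)\le C\sup_{B_{2r}}u_i^2$. The function $Y_1+Y_2+Y_3$ shows that $3/2$ is optimal.
\end{remark}

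\begin{remark}
By convexity, equal lunes minimize $\sum\lambda_1(\omega_i)^p$ for every $p\ge1$. In \cite{OV1} this is asked for all $p>0$, but it fails for small $p$ when $N\ge8$. Two caps of radius $\eps$ and their exterior have eigenvalues of order $\eps^{-2}$, $\eps^{-2}$, $\eps^{N-3}$, whose product tends to zero.
\end{remark}

\begin{remark}
Theorem \ref{thm:LV} bounds the vanishing order from below. We do not prove that the order is finite, nor do we estimate the size of the singular set, which are also among the questions of \cite{TVZ}.
\end{remark}

The argument is organized as follows. In Section \ref{sec:reduction} we lift $\R^N$ to a paraboloid in $\R^{N+1}$ and embed Theorem \ref{thm:gauss} in a family of weighted inequalities that depend linearly on the weight. We then concentrate the weight on a two-dimensional plane, which cuts the paraboloid along the lift of a circle or of a line. The idea of localization goes back to Payne and Weinberger \cite{PW} and to Lov\'asz and Simonovits \cite{LS}, and to Gromov \cite{Gr} for several constraints. Our version is a maximum principle modeled on Eldan's stochastic localization \cite{El}, with preserved linear constraints as in \cite{EKZ}. In Section \ref{sec:circle} we reduce the inequality on the circle to one for the angles of a triangle. Section \ref{sec:rigid} treats the equality cases, and Section \ref{sec:LV} contains the proofs of Theorems \ref{thm:mono} and \ref{thm:LV}.

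\subsubsection*{Notation}
\begin{itemize}
\item $Z(x)=(x,|x|^2/2)\in\R^{N+1}$, and $e=(0,\dots,0,1)\in\R^{N+1}$;
\item $B[z]=Bz\cdot z$ for a symmetric matrix $B$;
\item $\omega(\theta)=(\cos\theta,\sin\theta)$;
\item $|U|=\max_i u_i$.
\end{itemize}

\section{Preliminary reduction}\label{sec:reduction}

Given a function $\varphi$ on $\R^{N+1}$, let $V=\varphi\circ Z$ and
\[
A(u)=\int_{\R^N}\Big(|\nabla u|^2-\frac32\,\partial_e\varphi(Z)\,u^2\Big)e^{-V},\qquad M(u)=\int_{\R^N}u^2e^{-V}.
\]
We prove the following result.

\begin{proposition}\label{prop:weighted}
Let $\varphi$ be a convex polynomial of degree at most two. Every triple of compactly supported functions in $H^1(\R^N)$ satisfies
\[
R:=\sum_{i=1}^3\frac{A(u_i)}{M(u_i)}\ge0.
\]
\end{proposition}

For $\varphi(z)=e\cdot z$ this is the inequality of Theorem \ref{thm:gauss}, after a cut-off. In this section we reduce it to the next statement, which is proved in Section \ref{sec:circle}.

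\begin{proposition}\label{prop:circle}
Let $Q$ be a convex polynomial of degree at most two on $\R^2$. Every triple in $H^1(\Sph^1)$ satisfies
\[
\sum_{i=1}^3\frac{\int\big[(u_i')^2+\big(\frac32\,\omega\cdot\nabla Q(\omega)-\frac94\big)u_i^2\big]e^{-Q(\omega)}\,d\theta}{\int u_i^2e^{-Q(\omega)}\,d\theta}\ge0.
\]
\end{proposition}

We first regularize the triple. Let $f_i$ be a mollification of $u_i$, and set $g_i=f_i-\sum_{j\neq i}f_j-\eps$ with $\eps>0$. The functions $g_i^+$ approximate $u_i$ in $H^1$. By Sard's lemma we may therefore assume that
\begin{equation}\label{eq:regular}
\begin{gathered}
u_i=g_i^+\ \text{ with $g_i$ smooth},\qquad \nabla g_i\ne0\ \text{ on }\{g_i=0\},\\
\text{the sets }K_i=\{g_i\ge0\}\text{ are compact and pairwise disjoint.}
\end{gathered}
\end{equation}
We fix this triple for the rest of the section; constants may depend on it. Write $\varphi(z)=p\cdot z+\frac12B[z]$ with $B\ge0$, so that $R=R(p,B)$ is a smooth function. Put
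\[
d\rho_i=\frac{u_i^2e^{-V}dx}{M(u_i)},\qquad b_i=\int Z\,d\rho_i,\qquad E_i=\frac{\int|\nabla u_i|^2e^{-V}}{M(u_i)},
\]
and let $\rho=\frac13\sum\rho_i$, $b=\frac13\sum b_i$.

\begin{lemma}\label{lem:apriori}
There is $C$, independent of $(p,B)$, such that $R(p,B)\le0$ implies:
\begin{enumerate}
\item $E_i\le C$ and $\int B[Z-b]\,d\rho\le C$;
\item $\left|\int\nabla\varphi(Z)\cdot DZ\,X\,d\rho\right|\le C\|X\|_{C^1(\bigcup K_i)}$ for every smooth vector field $X$;
\item $|\nabla\varphi(b)|\le C(1+\|B\|^{1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Integration by parts gives
\begin{equation}\label{eq:parts}
\Big|\int\nabla V\cdot X\,d\rho_i\Big|=\frac{\big|\int\dive(u_i^2X)e^{-V}\big|}{M(u_i)}\le C\|X\|_{C^1(K_i)}\big(1+E_i^{1/2}\big).
\end{equation}
Write $Z=Z(x)$ and $Z'=Z(x')$. Since $Z-Z'=DZ(x)(x-x')-\frac12|x-x'|^2e$, we have
\[
\frac{B[Z-Z']}{|x-x'|^2}=\big(\nabla V(x)-\nabla V(x')\big)\cdot\frac{x-x'}{|x-x'|^2}-\frac{\partial_e\varphi(Z)+\partial_e\varphi(Z')}2.
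\]
We integrate against $d\rho_i(x)\,d\rho_j(x')$ and sum over $i<j$. The kernel $(x-x')/|x-x'|^2$ is smooth on $K_i\times K_j$, so \eqref{eq:parts} applies and yields
\[
R\ge\sum_iE_i+c\sum_{i<j}\iint B[Z-Z']\,d\rho_i\,d\rho_j-C\sum_i\big(1+E_i^{1/2}\big).
\]
The sum of the double integrals dominates $\int B[Z-b]\,d\rho$. This proves (1), and (2) follows from \eqref{eq:parts}.

Let $g=\nabla\varphi(b)=(g',g_{N+1})$ and $X=DZ^Tg=g'+g_{N+1}x$. We have $\nabla\varphi(Z)=g+B(Z-b)$ and $|B(Z-b)|^2\le\|B\|\,B[Z-b]$. Hence (1) and (2) give
\[
\int|X|^2d\rho\le C|g|\big(1+\|B\|^{1/2}\big).
\]
The sets $K_i$ are bounded and separated, so the variance of $\rho$ is bounded below and $\int|X|^2d\rho\ge c|g|^2$. This proves (3).
\end{proof}

From now on we assume by contradiction that $R(p_0,B_0)=-2\delta<0$.

\begin{lemma}\label{lem:thin}
For every $T>\|B_0\|$ there are $p_T$, $B_T\ge0$ and a two-dimensional subspace $\Pi_T\subset\R^{N+1}$ such that $R(p_T,B_T)\le-\delta$, $\|B_T\|\le T$, and $B_T\xi=T\xi$ for all $\xi\in\Pi_T^\perp$.
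\end{lemma}

\begin{proof}
We minimize
\[
R(p,B)-\frac{\delta\tr B}{(N+1)T}\qquad\text{over }p\in\R^{N+1},\quad 0\le B\le T\,\mathrm{Id}.
\]
The infimum is at most $-2\delta$, and $p=\nabla\varphi(b)-Bb$ is bounded on $\{R\le0\}$ by Lemma \ref{lem:apriori}. So there is a minimum point $(p,B)$, and $R(p,B)\le-\delta$.

Suppose that $(\ker(T\,\mathrm{Id}-B))^\perp$ has dimension at least three. Then it contains a unit vector $\xi$ with $\xi\cdot b_1=\xi\cdot b_2=\xi\cdot b_3=:\mu$. The pair $(p+s\xi,B+t\,\xi\otimes\xi)$ is admissible for all $s\in\R$ and small $t\ge0$. The corresponding weight $W=e^{-\varphi}$ satisfies $\partial_tW=-\frac12\partial_s^2W$. The quantities
\[
A(u_i)=\int\Big(W(Z)|\nabla u_i|^2+\frac32\,\partial_eW(Z)\,u_i^2\Big),\qquad M(u_i)=\int W(Z)\,u_i^2
\]
are linear in $W$, so they satisfy the same equation. At $s=t=0$ we have $\partial_sM(u_i)=-\mu M(u_i)$, with the same $\mu$ for all $i$. The quotient rule then gives
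\[
\partial_tR=-\frac12\partial_s^2R+\mu\,\partial_sR\le0,
\]
because $s=0$ is a minimum point. The trace increases strictly with $t$, which contradicts minimality. Thus $\ker(T\,\mathrm{Id}-B)$ has dimension at least $N-1$.
\end{proof}

We now let $T\to\infty$ along a subsequence, marking with the index $T$ the objects associated with $(p_T,B_T)$. We may assume that $\Pi_T\to\Pi$, $b_T\to b$ and $\rho_{i,T}\rightharpoonup\rho_i$, a probability measure on $K_i$. Let $P_T$ and $P_T^\perp$ be the orthogonal projections on $\Pi_T$ and $\Pi_T^\perp$. By Lemma \ref{lem:apriori}(1), $\int|P_T^\perp(Z-b_T)|^2d\rho_T\le C/T$. Hence each $\rho_i$ is supported on
\[
\Gamma=Z^{-1}(b+\Pi).
\]

Let us describe the fibers of $\zeta_T=P_T^\perp Z$. If $e\in\Pi_T$, they are parallel lines. Otherwise $\Pi_T=\{(v,x_0\cdot v):v\in L\}$ for a plane $L\subset\R^N$ and some $x_0\in L$. In this case the fibers are the orbits of the rotations about the axis $x_0+L^\perp$, and $\zeta_T$ is a submersion off the axis. The same holds for $\Pi$. Since $\Gamma$ meets the three sets $K_i$, it is a circle or a line. Consequently:
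\begin{itemize}
\item near $\Gamma\cap\bigcup K_i$, the unit tangent $\tau_T$ and the curvature vector $H_T$ of the fibers converge smoothly;
\item $\dive H_T=0$, since $H_T$ is either zero or $-(x_L-x_0)/|x_L-x_0|^2$, where $x_L$ is the projection of $x$ on $L$;
\item the first two derivatives of $Z$ along a fiber, with respect to arc length, belong to $\Pi_T$; they are $DZ\,\tau_T$ and $DZ\,H_T+e$;
\item the Jacobian of $\zeta_T$ is constant on each fiber, because $\zeta_T$ is invariant under the above translations or rotations.
\end{itemize}
We fix a cut-off function $0\le\eta\le1$, supported where these properties hold and equal to $1$ near $\Gamma\cap\bigcup K_i$.

\begin{lemma}\label{lem:limit}
No $u_i$ vanishes identically on $\Gamma$. Moreover, up to additive constants and to a further subsequence,
\[
\varphi_T(z)=q_T(z)+\frac T2\,|P_T^\perp z-m_T|^2,
\]
where $m_T-P_T^\perp b_T\to0$, the $q_T$ are convex polynomials of degree at most two with $\nabla q_T\in\Pi_T$, and $q_T\to q$.
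\end{lemma}

\begin{proof}
By \eqref{eq:regular}, $|\nabla u_i|\ge c$ on $\{0<u_i<\eps\}$ for small $\eps$. Thus $\rho_{i,T}(\{u_i<\eps\})\le\eps^2E_{i,T}/c^2\le\frac12$ for a fixed $\eps>0$. So $\rho_i$ charges $\Gamma\cap\{u_i\ge\eps\}$, which proves the first claim.

Let $g_T=\nabla\varphi_T(b_T)$, $g_T^0=P_Tg_T$ and $B_T^0=P_TB_TP_T$. Completing the square gives the stated form, with
\[
q_T(z)=g_T^0\cdot(z-b_T)+\frac12B_T^0[z-b_T],\qquad m_T=P_T^\perp\Big(b_T-\frac{g_T}T\Big).
\]
We have $g_T/T\to0$ by Lemma \ref{lem:apriori}(3). It remains to bound $B_T^0$ and $g_T^0$.

If $B_T^0$ were unbounded, Lemma \ref{lem:apriori}(1) would give a unit vector $\xi\in\Pi$ with $\xi\cdot(Z-b)=0$ on the support of $\rho$. Three distinct points of the paraboloid would then be collinear, which is impossible.

Next we apply Lemma \ref{lem:apriori}(2) to $X=\eta\,(g_T^0\cdot DZ\,\tau_T)\,\tau_T$. Since $DZ\,X\in\Pi_T$ and $B_T^0$ is bounded, we obtain
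\[
\int\eta\,(g_T^0\cdot DZ\,\tau_T)^2\,d\rho_T\le C|g_T^0|.
\]
If $g_T^0$ were unbounded, a unit vector of $\Pi$ would be normal to $Z(\Gamma)$ at three distinct points. This is impossible, as $Z(\Gamma)$ is an ellipse or a parabola.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weighted}]
We choose the additive constant in $\varphi_T$ so that
\[
e^{-V_T}=(T/2\pi)^{(N-1)/2}\,e^{-q_T(Z)}\,e^{-T|\zeta_T-m_T|^2/2}.
\]
By the coarea formula, $e^{-V_T}dx$ converges weakly to $c_0e^{-q(Z)}ds$ on $\Gamma$, where $s$ is arc length and $c_0>0$ is a constant. The weight is exponentially small on compact sets disjoint from $\Gamma$.

Since $DZ\,H_T+e\in\Pi_T$, we have
\[
\partial_e\varphi_T(Z)=\nabla q_T(Z)\cdot(DZ\,H_T+e)-\nabla V_T\cdot H_T .
\]
We insert this identity in $A$ and integrate the last term by parts, using $\dive H_T=0$. This gives
\[
A_T(u_i)\ge\int\eta\Big(|\nabla u_i|^2+3u_iH_T\cdot\nabla u_i-\frac32\nabla q_T(Z)\cdot(DZ\,H_T+e)\,u_i^2\Big)e^{-V_T}+o(1).
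\]
As $H_T\perp\tau_T$,
\[
|\nabla u_i|^2+3u_iH_T\cdot\nabla u_i\ge(\tau_T\cdot\nabla g_i)^2\,\mathbf 1_{\{g_i>0\}}-\frac94|H_T|^2u_i^2.
\]
The indicator function is lower semicontinuous, so we can pass to the limit. Let $\kappa$ be the curvature of $\Gamma$, and let $z(s)$ be the lift to $Z(\Gamma)$ of its arc length parametrization. The limit masses are positive by Lemma \ref{lem:limit}, and we find
\begin{equation}\label{eq:needle}
\sum_{i=1}^3\frac{\int\big[(u_i')^2-\big(\frac94\kappa^2+\frac32\nabla q(z)\cdot z''\big)u_i^2\big]e^{-q(z)}\,ds}{\int u_i^2e^{-q(z)}\,ds}\le-\delta .
\end{equation}

If $\kappa>0$, then $z(s)=F(\omega(\kappa s))$ for an affine map $F\colon\R^2\to\R^{N+1}$. With $Q=q\circ F$ we have $-\nabla q(z)\cdot z''=\kappa^2\,\omega\cdot\nabla Q(\omega)$. So the left side of \eqref{eq:needle} is $\kappa^2$ times the sum in Proposition \ref{prop:circle}, a contradiction.

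If $\Gamma$ is a line, then $z(s)=z(0)+sz'(0)+\frac12s^2e$. As $\kappa\to0$, this curve is the $C^2_\loc$ limit of
\[
z(0)+\frac{\sin\kappa s}\kappa\,z'(0)+\frac{1-\cos\kappa s}{\kappa^2}\,e ,
\]
which is an affine image of $\omega(\kappa s)$. The functions $u_i(s)$ have compact support. Hence \eqref{eq:needle} holds for these curves with $\delta/2$ in place of $\delta$ when $\kappa$ is small, and we reach the same contradiction.
\end{proof}

\section{An inequality on the circle}\label{sec:circle}

In this section we prove Proposition \ref{prop:circle}. Let $B=D^2Q$, $v(\theta)=Q(\omega(\theta))$ and $n(\theta)=\omega\cdot\nabla Q(\omega)$, so that $v''=B[\omega']-n$. After the substitution $\psi_i=u_ie^{-v/2}$, the claim reads
\begin{equation}\label{eq:schr}
\sum_{i=1}^3\frac{\int(\psi_i')^2+\mathcal V\psi_i^2}{\int\psi_i^2}\ge\frac{27}4,\qquad \mathcal V=\frac14(v')^2+2n-\frac12B[\omega'].
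\end{equation}

Each quotient is a weighted mean of the quotients on the components of $\{\psi_i>0\}$. We may thus assume that $\psi_1,\psi_2,\psi_3$ are the first Dirichlet eigenfunctions of three disjoint arcs, in counterclockwise order, with $\int\psi_j^2=1$. They are smooth on the closed arcs and have simple zeros at the endpoints.

For $0<t<1$, let $\theta_j(t)$ be the point of the $j$-th arc that leaves behind the mass $t$ of $\psi_j^2$. We choose $\theta_1<\theta_2<\theta_3<\theta_4:=\theta_1+2\pi$, and set
\[
d_j=\frac{\theta_{j+1}-\theta_j}2,\qquad c_j=\cot d_j .
\]
The $d_j$ are the angles of a triangle. We estimate both energies in terms of them.

\begin{lemma}\label{lem:kinetic}
For every $t$,
\[
\sum_j\int(\psi_j')^2\ge\sum_j\frac{\pi^2}{(\theta_{j+1}-\theta_j)^2}=\sum_j\frac{\pi^2}{4d_j^2}.
\]
The inequality holds on a circle of any length.
\end{lemma}

\begin{proof}
On each arc define $s(\theta)\in(0,\pi)$ by requiring that the mass of $\psi_j^2$ before $\theta$ equal $\frac2\pi\int_0^s\sin^2$. Let $y=s'$ on the arcs and $y=0$ elsewhere. Then $\psi_j^2=\frac2\pi y\sin^2s$, and $y$ is bounded because the zeros of $\psi_j$ are simple. Differentiating, we get
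\[
\pi(\psi_j')^2=y^3+(y^2\sin s\cos s)'+\frac{(y')^2}{2y}\sin^2s .
\]
Therefore $\sum_j\int(\psi_j')^2\ge\frac1\pi\int y^3$. The value $s(\theta_j(t))$ does not depend on $j$, so $\int_{\theta_j}^{\theta_{j+1}}y=\pi$. H\"older's inequality gives $\int_{\theta_j}^{\theta_{j+1}}y^3\ge\pi^3(\theta_{j+1}-\theta_j)^{-2}$.
\end{proof}

The next estimate does not depend on $Q$.

\begin{lemma}\label{lem:potential}
For every $t$, $\ \sum_j\mathcal V(\theta_j)\ge2-2\sum_jc_j^2$.
\end{lemma}

\begin{proof}
The subscript $j$ denotes evaluation at $\theta_j$, and indices are taken modulo $3$. The unit vector $\nu_j=\omega'(\theta_j+d_j)$ satisfies $\omega_{j+1}-\omega_j=2\sin d_j\,\nu_j$ and
\begin{equation}\label{eq:chord}
\nu_j=\cos d_j\,\omega_j'-\sin d_j\,\omega_j=\cos d_j\,\omega_{j+1}'+\sin d_j\,\omega_{j+1}.
\end{equation}
We multiply the identity $\nabla Q(\omega_{j+1})-\nabla Q(\omega_j)=2\sin d_j\,B\nu_j$ by $\nu_j/\sin d_j$. By \eqref{eq:chord},
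\[
c_j(v_{j+1}'-v_j')+n_j+n_{j+1}=2B[\nu_j].
\]
Summing over $j$, we obtain
\[
2\sum_jn_j=2\sum_jB[\nu_j]+\sum_j(c_j-c_{j-1})v_j' .
\]
Since $\omega_j'+\omega_{j+1}'=2\cos d_j\,\nu_j$ and $B\ge0$,
\[
4\sum_jB[\nu_j]\ge\sum_jB[\omega_j'+\omega_{j+1}']=\sum_jB[\omega_j']+B\Big[\sum_j\omega_j'\Big]\ge\sum_jB[\omega_j'].
\]
It follows that
\[
\sum_j\mathcal V(\theta_j)\ge\sum_j\Big(\frac14(v_j')^2+(c_j-c_{j-1})v_j'\Big)\ge-\sum_j(c_j-c_{j-1})^2 .
\]
To conclude, recall that the cotangents of the angles of a triangle satisfy $c_1c_2+c_2c_3+c_3c_1=1$.
\end{proof}

\begin{lemma}\label{lem:triangle}
If $d_j>0$ and $d_1+d_2+d_3=\pi$, then
\[
\sum_j\Big(\frac{\pi^2}{4d_j^2}-2\cot^2d_j\Big)\ge\frac{19}4 .
\]
\end{lemma}

\begin{proof}
Equality holds for $d_j=\pi/3$, so we must show that this is a minimum point. Put $d=\pi x$ and use the expansion
\[
\frac{\pi^2}{\sin^2\pi x}=\frac1{x^2}+\frac1{(1-x)^2}+h(x),\qquad h(x)=\sum_{m\ge1}\Big(\frac1{(m+x)^2}+\frac1{(m+1-x)^2}\Big).
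\]
The summand of the lemma equals $2+\frac2{\pi^2}\big(F_1(x)+F_2(x)\big)$, where
\[
F_1(x)=\frac1{8x^2}-\frac1{(1-x)^2},\qquad F_2(x)=\frac{\pi^2-9}{8x^2}-h(x).
\]
Let $x_1+x_2+x_3=1$. Popoviciu's inequality \cite{Po} states that, for convex $f$,
\[
\sum_j f(x_j)+3f\Big(\frac13\Big)\ge2\sum_{i<j}f\Big(\frac{x_i+x_j}2\Big).
\]
For $f(x)=x^{-2}$ it gives $\sum_jF_1(x_j)\ge-\frac{27}8=3F_1(\frac13)$.

Next, for $0<x<1$,
\[
\frac1{x^2}-9+54\Big(x-\frac13\Big)=\frac{9(6x+1)}{x^2}\Big(x-\frac13\Big)^2\ge63\Big(x-\frac13\Big)^2 .
\]
The function $h''$ is convex and symmetric about $\frac12$, so $h''\le h''(0)=6\big(\frac{\pi^4}{45}-1\big)<8$ on $[0,1]$. Since $63(\pi^2-9)/8>6>4$, the graph of $F_2$ lies above its tangent line at $\frac13$. Hence $\sum_jF_2(x_j)\ge3F_2(\frac13)$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:circle}]
We have $\int\mathcal V\psi_j^2=\int_0^1\mathcal V(\theta_j(t))\,dt$. By the three lemmas, the sum in \eqref{eq:schr} is at least
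\[
\int_0^1\Big[2+\sum_j\Big(\frac{\pi^2}{4d_j^2}-2\cot^2d_j\Big)\Big]dt\ge\frac{27}4 .\qedhere
\]
\end{proof}

\section{Optimal triples are planar}\label{sec:rigid}

The inequality of Theorem \ref{thm:gauss} is now established. Let $(u_1,u_2,u_3)$ achieve equality, with $\int u_i^2d\gamma=1$ and $\lambda_i=\int|\nabla u_i|^2d\gamma>0$. Multiplying $u_i$ by $1+\eps\eta$ and differentiating in $\eps$, we obtain
\begin{equation}\label{eq:EL}
\int\nabla u_i\cdot\nabla(\eta u_i)\,d\gamma=\lambda_i\int\eta u_i^2\,d\gamma
\end{equation}
for every bounded Lipschitz $\eta$. In the sense of distributions this means
\begin{equation}\label{eq:ELd}
\frac12\Delta(u_i^2)-|\nabla u_i|^2-\frac12x\cdot\nabla(u_i^2)+\lambda_iu_i^2=0 .
\end{equation}

Take $\eta=\sigma^2$ with $\sigma=\exp(\eps\min\{|x|^2,n\})$. Then \eqref{eq:EL} becomes
\[
\int|\nabla(\sigma u_i)|^2d\gamma=\int(\lambda_i\sigma^2+|\nabla\sigma|^2)u_i^2\,d\gamma .
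\]
We combine this with $|\nabla\sigma|\le2\eps|x|\sigma$ and the standard inequality $\int|x|^2f^2d\gamma\le\int(4|\nabla f|^2+2Nf^2)\,d\gamma$. Letting $n\to\infty$, we find that $e^{\eps|x|^2}(u_i^2+|\nabla u_i|^2)\in L^1(\gamma)$ for small $\eps>0$. This justifies the cut-offs and the expansions below.

Let $b_i=\int Zu_i^2\,d\gamma$ and $\Xi=\{\xi\in\R^{N+1}:\xi\cdot b_1=\xi\cdot b_2=\xi\cdot b_3\}$. Note that $\dim\Xi\ge N-1$.

\begin{lemma}\label{lem:sym}
Let $\xi=(\xi',\xi_{N+1})\in\Xi$. If $\xi_{N+1}=0$, then $\xi'\cdot\nabla u_i=0$ for all $i$. If $\xi_{N+1}\ne0$, then $x\cdot\nabla u_i=\lambda_iu_i$ for all $i$.
\end{lemma}

\begin{proof}
Set $\ell=\xi\cdot(Z-b_1)$, so that $\int\ell u_i^2\,d\gamma=0$ for every $i$. Let
\[
X=\nabla\ell=\xi'+\xi_{N+1}x,\qquad D_i=u_iX\cdot\nabla u_i-\frac32\xi_{N+1}u_i^2 .
\]
We apply Proposition \ref{prop:weighted} with
\[
\varphi(z)=e\cdot z+s\,\xi\cdot(z-b_1)+\frac t2\big(\xi\cdot(z-b_1)\big)^2,\qquad |s|\text{ small},\quad t\ge0,
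\]
to the triple $\sigma_iu_i$, where $\sigma_i=1+s\eta_i$ and $\eta_i\in C_c^\infty$. Let $f=e^{-s\ell-t\ell^2/2}$. Using \eqref{eq:EL} with $\eta=f\sigma_i^2$, together with $\sum(\lambda_i-\frac32)=0$, we obtain
\[
\sum_i\frac{\int f\big(u_i^2|\nabla\sigma_i|^2+(s+t\ell)\sigma_i^2D_i\big)\,d\gamma}{\int f\sigma_i^2u_i^2\,d\gamma}\ge0 .
\]
For $s=0$ and $t\to0^+$ this gives $\sum_i\int\ell D_i\,d\gamma\ge0$.

Now take $t=0$, and write $\bar D_i=\int D_i\,d\gamma$. The left side vanishes at $s=0$, so its coefficient of $s^2$ is non-negative:
\[
\sum_i\int\big(u_i^2|\nabla\eta_i|^2+2\eta_i(D_i-\bar D_iu_i^2)\big)\,d\gamma\ge\sum_i\int\ell D_i\,d\gamma\ge0 .
\]
Since the $\eta_i$ are arbitrary, the linear term must vanish. Hence $D_i=\bar D_iu_i^2$, that is, $X\cdot\nabla u_i=\mu_iu_i$ for some constants $\mu_i$.

If $\xi_{N+1}=0$ and $\xi\neq0$, we may assume that $X$ is the first coordinate vector. Then $e^{-\mu_ix_1}u_i$ does not depend on $x_1$. After multiplication by $e^{-2\mu_ix_1}$, the only term of \eqref{eq:ELd} that depends on $x_1$ is $-\mu_ix_1e^{-2\mu_ix_1}u_i^2$. Hence $\mu_i=0$.

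If $\xi_{N+1}\ne0$, we may assume that $X=x-x_0$. Then $u_i$ is homogeneous of degree $\mu_i$ about $x_0$, and \eqref{eq:ELd} becomes
\[
\Big(\frac12\Delta(u_i^2)-|\nabla u_i|^2\Big)-\frac12x_0\cdot\nabla(u_i^2)+(\lambda_i-\mu_i)u_i^2=0 .
\]
The three terms have different homogeneities, so each of them vanishes away from $x_0$. Thus $\mu_i=\lambda_i$ and $x_0\cdot\nabla u_i=0$.
\end{proof}

\begin{lemma}\label{lem:line}
For every triple in $H^1(\R,\gamma)$, the sum of the three Rayleigh quotients is at least $2\pi-\frac32>\frac92$.
\end{lemma}

\begin{proof}
With $\psi=ue^{-x^2/4}$, the quotients become those of $-\partial_x^2+\frac{x^2}4-\frac12$. As in Section \ref{sec:circle}, after a cut-off we may consider the first eigenfunctions of three disjoint bounded intervals. Let $x_1(t)<x_2(t)<x_3(t)$ be the points leaving behind mass $t$, and let $L=x_3-x_1$. Lemma \ref{lem:kinetic}, on a large circle, bounds the total kinetic energy from below by $8\pi^2/L^2$. Moreover $\frac14\sum x_j^2\ge L^2/8$. It remains to note that $8\pi^2/L^2+L^2/8\ge2\pi$ and to integrate in $t$.
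\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:gauss} and \ref{thm:sphere}]
For $f\in H^1(\Sph^{N-1})$ and $a>0$, integration in polar coordinates shows that the Gaussian Rayleigh quotient of $|x|^af(x/|x|)$ is
\begin{equation}\label{eq:cone}
\frac{a^2+\chi(\chi+N-2)}{2a+N-2},\qquad \chi=\chi(f).
\end{equation}
This equals $a$ exactly when $a=\chi$. In particular, $Y$-triples achieve equality in Theorem \ref{thm:gauss}.

Conversely, consider an optimal triple. If $\Xi\subset\{\xi_{N+1}=0\}$, then Lemma \ref{lem:sym} shows that the triple depends on one variable, against Lemma \ref{lem:line}. So $\Xi\not\subset\{\xi_{N+1}=0\}$, and the intersection of these two spaces has dimension at least $N-2$. By Lemma \ref{lem:sym}, after a rotation, $u_i=r^{\lambda_i}f_i(\vartheta)$ with $f_i\in H^1(\Sph^1)$.

By \eqref{eq:cone} in dimension two and Wirtinger's inequality,
\[
\lambda_i=\chi(f_i)\ge\frac{\pi}{|\{f_i>0\}|}.
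\]
The three lengths add up to at most $2\pi$, while $\sum\lambda_i=\frac92$. So each length is $2\pi/3$ and equality holds in Wirtinger's inequality. Thus the triple is a $Y$-triple.

Theorem \ref{thm:sphere} follows by applying Theorem \ref{thm:gauss} to $|x|^{\chi(f_i)}f_i(x/|x|)$. The bound on the eigenvalues follows because $\chi\mapsto\chi(\chi+N-2)$ is increasing and convex.
\end{proof}

\section{High multiplicity points have order at least $3/2$}\label{sec:LV}

We first derive the monotonicity formulae, by the classical computations of \cite{ACF,Ca}.

\begin{proof}[Proof of Theorem \ref{thm:mono}]
We only need to consider radii, or times, for which the product is positive.

(1) By subharmonicity, for almost every $r$,
\[
I_i(r)\le r^{2-N}\int_{\partial B_r}\Big(u_i\partial_ru_i+\frac{N-2}{2r}u_i^2\Big).
\]
In particular the trace of $u_i$ on $\partial B_r$ is non-trivial. Let $\chi_i(r)$ be its characteristic constant. Then
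\begin{align*}
I_i'(r)&=r^{2-N}\int_{\partial B_r}\Big((\partial_ru_i)^2+\frac{\chi_i(\chi_i+N-2)}{r^2}u_i^2\Big)\\
&\ge\frac{2\chi_i}rI_i(r)+r^{2-N}\int_{\partial B_r}\Big(\partial_ru_i-\frac{\chi_i}ru_i\Big)^2 .
\end{align*}
Hence $rJ'/J\ge2\sum\chi_i-9\ge0$ by Theorem \ref{thm:sphere}.

If $J$ is a positive constant, then for almost every $r$ the trace is that of a $Y$-triple and $r\partial_ru_i=\frac32u_i$. So the triple is homogeneous, and it is a $Y$-triple. The converse is clear.

(2) Let $\mathcal I_i(t)$ be the $i$-th factor. Since $(\Delta-\partial_t)u_i^2\ge2|\nabla u_i|^2$, we have $2\mathcal I_i(t)\le\int u_i^2(x,-t)G(x,t)\,dx$. Therefore $t\,\mathcal I_i'(t)\ge\lambda_i(t)\,\mathcal I_i(t)$ for almost every $t$, where $\lambda_i(t)$ is the Gaussian Rayleigh quotient of $u_i(\sqrt{2t}\,\cdot,-t)$. Theorem \ref{thm:gauss} gives $\sum\lambda_i(t)\ge\frac92$.
\end{proof}

We turn to Theorem \ref{thm:LV}. By adding a variable we may assume that $N\ge3$. Constants now depend only on $N$ and $(a_{ij})$. For $U\in\Scal(B_1)$ with $m(0)\ge3$, we write
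\[
S(r)=\sup_{B_r}|U|>0,\qquad \sigma(r)=r^{-3/2}S(r).
\]
Each $u_i$ is harmonic where it is positive, so $\Delta(u_i^2)=2|\nabla u_i|^2$. Moreover $U(0)=0$. Green's formula and the mean value inequality then give
\begin{equation}\label{eq:IS}
c\sup_{B_{r/2}}u_i^2\le I_i(r)\le C\sup_{B_{2r}}u_i^2 .
\end{equation}

The product formula controls $S(r)$ only when three components are comparable. In the other case we compare with a harmonic function. Given $i\ne j$, let
\[
f=u_i-\frac{a_{ij}}{a_{ji}}u_j,\qquad g=\sum_{l\ne i,j}u_l .
\]
The inequalities for $\widehat u_i$ and $\widehat u_j$ show that $\pm f-Cg$ are superharmonic for a suitable $C$. Thus, if $h$ is the harmonic replacement of $f$ in a ball $D$,
\begin{equation}\label{eq:replace}
|f-h|\le C\sup_Dg\qquad\text{in }D .
\end{equation}
The next lemma is a version of the clean-up lemma of Caffarelli, Karakhanyan and Lin \cite{CKL}.

\begin{lemma}\label{lem:clean}
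There is $\eps_0>0$ with the following property. If $\ell$ is affine and $|f-\ell|+g\le\eps_0|\nabla\ell|\,r$ in $B_r$, then $g\equiv0$ in $B_{r/2}$.
\end{lemma}

\begin{proof}
We may assume that $r=|\nabla\ell|=1$. Fix $x\in B_{1/2}$, and suppose that $|f-\ell|+g\le\eps\varrho$ in $B_\varrho(x)$, with $|\nabla\ell|\ge\frac12$.

Since $f=0$ where $g>0$, the subharmonic function $g$ is supported in the slab $\{|\ell|\le\eps\varrho\}$. The mean value inequality gives $g\le C\eps^2\varrho$ in $B_{\varrho/2}(x)$. Let $h$ be the harmonic replacement of $f$ in that ball, so that $|h-\ell|\le\eps\varrho$, and let $\tilde\ell$ be the tangent affine function of $h$ at $x$. Then $|\nabla\tilde\ell-\nabla\ell|\le C\eps$ and, by \eqref{eq:replace},
\[
|f-\tilde\ell|+g\le C(\theta^2\eps+\eps^2)\varrho\le\frac\eps2\,\theta\varrho\qquad\text{in }B_{\theta\varrho}(x),
\]
provided that $\theta$, and then $\eps$, are small.

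We iterate, starting from $\varrho=\frac12$ and $\eps=2\eps_0$. If $\eps_0$ is small, the slopes stay above $\frac12$. So $f$ does not vanish identically in any neighborhood of $x$, and this forces $g(x)=0$.
\end{proof}

\begin{lemma}\label{lem:dich}
There are $\theta\in(0,\frac14)$ and $\eps>0$ such that, for every $r<1$, at least one of the following holds:
\begin{enumerate}
\item $\sigma(\theta r)\le\theta^{1/4}\sigma(r)$;
\item three components satisfy $\sup_{B_{r/2}}u_i\ge\eps S(r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $r=S(r)=1$. If (2) fails, we can choose $i,j$ so that $g\le k\eps$ in $B_{1/2}$. Let $h$ be the harmonic replacement of $f$ in $B_{1/2}$, and let $\ell(x)=\nabla h(0)\cdot x$. Since $f(0)=0$, \eqref{eq:replace} gives
\[
|f-\ell|+g\le C(\eps+\varrho^2)\qquad\text{in }B_\varrho,\quad \varrho\le\tfrac14 .
\]
As $m(0)\ge3$, the conclusion of Lemma \ref{lem:clean} cannot hold in $B_{\sqrt\eps}$. Hence $|\nabla\ell|\le C\sqrt\eps$, and $S(\theta)\le C(\theta^2+\sqrt\eps)$. This is at most $\theta^{7/4}$ if $\theta$, and then $\eps$, are small.
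\end{proof}

\begin{lemma}\label{lem:compact}
A sequence of elements of $\Scal(\Omega)$ that is locally uniformly bounded has a subsequence converging locally uniformly, and in $H^1_\loc$, to an element of $\Scal(\Omega)$.
\end{lemma}

\begin{proof}
Let $U\in\Scal(B_1)$ with $U(0)=0$ and $|U|\le1$. We claim that $|U|\le1-c$ in $B_{1/2}$ for a small $c>0$. Otherwise the weak Harnack inequality gives $\int_{B_{3/4}}(1-u_i)\le Cc$ for some $i$. Since $\widehat u_i\ge1-C(1-u_i)$, the superharmonic function $\widehat u_i$ would have positive mean on $B_{3/4}$, whereas $\widehat u_i(0)=0$.

Iterating the claim at each zero of $U$, and using harmonicity elsewhere, we obtain a local H\"older estimate. Caccioppoli's inequality gives a local $H^1$ bound, and the conditions defining $\Scal$ pass to the limit. Finally, the identity $2|\nabla u_i|^2=\Delta(u_i^2)$ turns weak convergence in $H^1_\loc$ into strong convergence.
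\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LV}]
Let $r\le\frac12$, and suppose that alternative (2) of Lemma \ref{lem:dich} holds. Applying \eqref{eq:IS} and Theorem \ref{thm:mono} to those three components, we get
\begin{equation}\label{eq:sigmaJ}
c\,\sigma(r)^6\le J(r)\le J(1/2)\le C\sigma(1)^6 .
\end{equation}
In both alternatives, therefore, $\sigma(\theta r)\le\max\{\sigma(r),C\sigma(1)\}$. By iteration $\sigma(r)\le C\sigma(1)$ for all $r<1$, which is \eqref{eq:growth}. By scaling,
\begin{equation}\label{eq:quasi}
\sigma(r)\le C\sigma(r')\qquad\text{whenever }r<r'\le1 .
\end{equation}

Next, place $c_1Y_1,c_2Y_2,c_3Y_3$ in three distinct positions $i,j,l$, and let the other components vanish. The codimension-two axis is negligible for the differential inequalities. So this $k$-tuple belongs to $\Scal$ exactly when the transmission conditions on the three interfaces hold:
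\[
c_1a_{ji}=c_2a_{ij},\qquad c_2a_{lj}=c_3a_{jl},\qquad c_3a_{il}=c_1a_{li}.
\]
These equations have a positive solution if and only if $\alpha_{ijl}=0$. In that case the exponent $3/2$ is attained.

Finally, suppose that all the $\alpha_{ijl}$ are non-zero. By scaling, it suffices to find $\varrho\in(0,1)$ such that $\sigma(\varrho)\le\frac12\sigma(1)$ for every $U$ as in the statement. If there is no such $\varrho$, we can find $U_n$ and $\varrho_n\to0$ with $\sigma_n(1)=1$ and $\sigma_n(\varrho_n)>\frac12$. By \eqref{eq:quasi},
\[
c\le\sigma_n\le C\qquad\text{on }[\varrho_n,1].
\]
Alternative (1) can then occur only a bounded number of times in a row. So alternative (2) holds at some radius in $[\varrho_n,C\varrho_n]$, for three indices $i,j,l$ that we may take independent of $n$. By \eqref{eq:sigmaJ} and monotonicity, the corresponding products satisfy $c\le J_n\le C$ on $[C\varrho_n,\frac12]$.

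Since $J_n$ is monotone and $\varrho_n\to0$, there are $r_n$ and $L_n\to\infty$ such that
\[
[r_n/L_n,L_nr_n]\subset[C\varrho_n,\tfrac12],\qquad J_n(L_nr_n)-J_n(r_n/L_n)\to0 .
\]
The rescalings $r_n^{-3/2}U_n(r_nx)$ are bounded by $C|x|^{3/2}$ in $B_{L_n}$. By Lemma \ref{lem:compact}, a subsequence converges to some $\bar U\in\Scal(\R^N)$. The weighted energies $I_i(r)$ converge as well, since \eqref{eq:IS} makes the contribution of small balls uniformly small.

The product $J$ of the components $i,j,l$ of $\bar U$ is thus a positive constant. By Theorem \ref{thm:mono} these components form a $Y$-triple. Their positivity sets cover almost all of $\R^N$, so the other components vanish. By the previous step $\alpha_{ijl}=0$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACF} H.~W. Alt, L.~A. Caffarelli, A.~Friedman, Variational problems with two phases and their free boundaries, \emph{Trans. Amer. Math. Soc.} 282 (1984).

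\bibitem{Bi} C.~J. Bishop, Some questions concerning harmonic measure, in \emph{Partial differential equations with minimal smoothness and applications}, IMA Vol. Math. Appl. 42, Springer, 1992.

\bibitem{Ca} L.~A. Caffarelli, A monotonicity formula for heat functions in disjoint domains, in \emph{Boundary value problems for partial differential equations and applications}, Masson, 1993.

\bibitem{CKL} L.~A. Caffarelli, A.~L. Karakhanyan, F.-H. Lin, The geometry of solutions to a segregation problem for nondivergence systems, \emph{J. Fixed Point Theory Appl.} 5 (2009).

\bibitem{CS} L.~A. Caffarelli, S.~Salsa, \emph{A geometric approach to free boundary problems}, Amer. Math. Soc., 2005.

\bibitem{CTV1} M.~Conti, S.~Terracini, G.~Verzini, Asymptotic estimates for the spatial segregation of competitive systems, \emph{Adv. Math.} 195 (2005).

\bibitem{CTV2} M.~Conti, S.~Terracini, G.~Verzini, On a class of optimal partition problems related to the Fu\v{c}\'{\i}k spectrum and to the monotonicity formulae, \emph{Calc. Var. Partial Differential Equations} 22 (2005).

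\bibitem{El} R.~Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, \emph{Geom. Funct. Anal.} 23 (2013).

\bibitem{EKZ} R.~Eldan, F.~Koehler, O.~Zeitouni, A spectral condition for spectral gap: fast mixing in high-temperature Ising models, \emph{Probab. Theory Related Fields} 182 (2022).

\bibitem{FH} S.~Friedland, W.~K. Hayman, Eigenvalue inequalities for the Dirichlet problem on spheres and the growth of subharmonic functions, \emph{Comment. Math. Helv.} 51 (1976).

\bibitem{Gr} M.~Gromov, Isoperimetry of waists and concentration of maps, \emph{Geom. Funct. Anal.} 13 (2003).

\bibitem{HHT} B.~Helffer, T.~Hoffmann-Ostenhof, S.~Terracini, On spectral minimal partitions: the case of the sphere, in \emph{Around the research of Vladimir Maz'ya III}, Springer, 2010; arXiv:0903.3326.

\bibitem{LS} L.~Lov\'asz, M.~Simonovits, Random walks in a convex body and an improved volume algorithm, \emph{Random Structures Algorithms} 4 (1993).

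\bibitem{OV1} R.~Ognibene, B.~Velichkov, Structure of the free interfaces near triple junction singularities in harmonic maps and optimal partition problems, arXiv:2412.00781.

\bibitem{PW} L.~E. Payne, H.~F. Weinberger, An optimal Poincar\'e inequality for convex domains, \emph{Arch. Rational Mech. Anal.} 5 (1960).

\bibitem{Po} T.~Popoviciu, Sur certaines in\'egalit\'es qui caract\'erisent les fonctions convexes, \emph{An. \c{S}tiin\c{t}. Univ. Al. I. Cuza Ia\c{s}i} 11 (1965).

\bibitem{ST} N.~Soave, S.~Terracini, Liouville theorems and 1-dimensional symmetry for solutions of an elliptic system modelling phase separation, \emph{Adv. Math.} 279 (2015).

\bibitem{Su} M.~Sundqvist, The Y-partition is the optimal three-partition for the disc and the harmonic oscillator, arXiv:2609.21964.

\bibitem{TVZ} S.~Terracini, G.~Verzini, A.~Zilio, Spiraling asymptotic profiles of competition-diffusion systems, \emph{Comm. Pure Appl. Math.} 72 (2019); arXiv:1707.01051.

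\bibitem{Ve} B.~Velichkov, A note on the monotonicity formula of Caffarelli--Jerison--Kenig, \emph{Rend. Lincei Mat. Appl.} 25 (2014).

\end{thebibliography}

\end{document}
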